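\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{subsection}
\numberwithin{equation}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Mg}{\mathcal{M}_{g,r}}
\newcommand{\Mgbar}{\overline{\mathcal{M}}_{g,r}}

\title[Mumford goodness of K\"ahler--Einstein metrics]{Mumford goodness of K\"ahler--Einstein metrics on complements of normal crossing divisors}
\author{Claude}
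\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a projective manifold $X$ and a normal crossing divisor $D$ with $K_X+D$ ample, the complement of $D$ carries a unique complete K\"ahler--Einstein metric of Ricci curvature $-1$.
We prove that this metric is good, in the sense of Mumford, on the logarithmic tangent bundle.
In particular, the K\"ahler--Einstein metric on the moduli space of curves is good along the Deligne--Mumford boundary.
The proof rests on an asymptotic formula for the metric along each branch of $D$, uniform up to all crossings, in which the logarithmic correction affects only the normal direction.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a connected projective manifold of dimension $n$ and $D$ a reduced normal crossing divisor on $X$ such that $K_X+D$ is ample. By the work of Cheng--Yau, Kobayashi and Tian--Yau, there is a unique complete K\"ahler metric $\omega$ on $X\setminus D$ with $\Ric\omega=-\omega$ \cite{CY80} \cite{Kob84} \cite{TY87}. We view it as a Hermitian metric on the logarithmic tangent bundle $T_X(-\log D)$ which degenerates along $D$. In coordinates where $D=\{z_1\cdots z_k=0\}$, set
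$$ e_a=z_a\frac{\partial}{\partial z_a},\quad \tau_a=-\log|z_a|^2\quad (a\leq k),\qquad\qquad e_a=\frac{\partial}{\partial z_a},\quad \tau_a=1\quad (a>k). $$
The $e_a$ form a holomorphic frame of $T_X(-\log D)$. A differential form has \emph{Poincar\'e growth} if it is bounded on the vector fields $P_a=\tau_ae_a$ and their conjugates. Let $h$ be the matrix of $\omega$ in the frame $(e_a)$. The metric is \emph{good} if, in every such chart,
\begin{itemize}
\item the entries of $h$ and $(\det h)^{-1}$ grow at most polynomially in the $\tau_a$; and
\item the entries of the connection matrix $\partial h\cdot h^{-1}$, and their exterior derivatives, have Poincar\'e growth.
\end{itemize}

Mumford introduced this condition for arbitrary vector bundles. He proved that the Chern forms of a good metric represent the Chern classes of the bundle on $X$, and that the invariant metrics on automorphic bundles are good \cite{Mum77}. A variant of the condition is the starting point for arithmetic characteristic classes of singular Hermitian bundles \cite{BKK05}.

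Outside the locally symmetric case, goodness has been studied most closely on the moduli space of curves. Wolpert proved it for the fiberwise hyperbolic metric on the universal curve \cite{Wol90}. Liu, Sun and Yau proved it for the Weil--Petersson, Ricci and perturbed Ricci metrics \cite{LSY08a}. For the K\"ahler--Einstein metric, they established bounded geometry \cite{LSY05} and announced a generalized goodness condition (see \cite{LSY08b}, \cite{LSY09} and the account in \cite{Wol08}). To our knowledge, whether the K\"ahler--Einstein metric satisfies Mumford's original condition has remained open, both on the moduli space and on a general pair whose boundary has crossings.

We have the following theorem, in which the components of $D$ are allowed to cross themselves.

\begin{mainthm}
\label{mainGood}
The K\"ahler--Einstein metric of $X\setminus D$ is good on $T_X(-\log D)$, and the dual metric is good on $\Omega^1_X(\log D)$.
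\end{mainthm}

We show more precisely that the coefficients of the connection forms stay bounded under any number of differentiations by the $P_a$ and $\overline{P}_a$. By passing to a level structure, we get the result for the moduli space $\Mg$ of curves of genus $g$ with $r$ marked points.

\begin{maincor}
\label{mainModuli}
Let $3g-3+r>0$. The complete K\"ahler--Einstein metric of $\Mg$ is good on the logarithmic tangent and cotangent bundles of the Deligne--Mumford stack $\Mgbar$.
\end{maincor}

Goodness is preserved by pullback. Thus, Chern--Weil theory for $\omega$ holds at the level of currents on every variety mapping to $X\setminus D$.

\begin{maincor}
\label{mainChern}
Let $X'$ be a projective manifold with a normal crossing divisor $D'$ and let $\phi\colon X'\to X$ be a morphism with $\phi^{-1}(D)\subset D'$. Then the pullback of the $j$-th Chern form of $\omega$ defines a closed current on $X'$ which represents $\phi^*c_j(T_X(-\log D))$.
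\end{maincor}

The difficulty in Theorem \ref{mainGood} is that the vectors $e_a$ have lengths of different orders. The standard estimates bound the connection matrix in the frame $(P_a)$. Passing to the frame $(e_a)$ multiplies its entries by the unbounded ratios $\tau_b/\tau_a$. To absorb these, we need the mixed terms of the metric to decay like $1/\tau_b$, with no loss at all. A loss of $\log\tau_b$ can already destroy goodness (Remark \ref{rmkNotGood}).

Such a logarithm does occur in $\omega$. When $D$ is smooth, the asymptotics of $\omega$ are studied in \cite{Sch98}, \cite{Wu06}, \cite{RZ12} and \cite{JS22}. Rochon and Zhang found that the first correction to the potential is a multiple of $(\log\tau)/\tau$. It is harmless in this case because its coefficient is locally constant on $D$. When $D$ has simple normal crossings, they proved that $\omega$ approaches a product metric along each component at a rate $\tau^{-\nu}$ for some $\nu>0$ \cite[Theorem 2]{RZ12}.

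Theorem \ref{mainGood} follows from a sharp form of the last result. Write $F=\OO(w)$ if $F$ and each of its iterated derivatives by the $P_a,\overline{P}_a$ is bounded by a multiple of $w$. For a tensor, this refers to its components in the frame $P_a,\overline{P}_a$. Let
$$ \alpha_a=\frac{2i\,dz_a\wedge d\overline{z}_a}{|z_a|^2\,\tau_a^2}\qquad (a\leq k) $$
be the cusp metric in the variable $z_a$. The branch $\{z_1=0\}$ determines a component $Y$ of the normalization of $D$. The complement of the other branches in $Y$ has its own K\"ahler--Einstein metric $\omega_Y$, which we pull back by $z\mapsto(z_2,\dots,z_n)$.

\begin{mainthm}
\label{mainAsymptotics}
Near any point of $D$, and in coordinates as above, there is a real function $G$ with $dG=\OO(1)$ and $|G|\leq C\log\tau_1$ such that
$$ \omega=\left(1+\frac{G}{\tau_1}\right)\alpha_1+\omega_Y+\OO\left(\frac{1}{\tau_1}\right). $$
\end{mainthm}

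The estimates are uniform in $\tau_2,\dots,\tau_k$, whatever their sizes relative to $\tau_1$. The function $G$ cannot be taken to be bounded, even for a smooth plane quartic \cite{RZ12}. The point is that its derivatives are bounded, so that the logarithm appears only in the coefficient of $\alpha_1$.

\subsection*{Method of proof}
Let $v$ be the logarithm of the ratio of $\omega^n$ to the volume form of the product model along $Y$. A barrier argument gives $v=\OO(\tau_1^{-\beta})$ for all $\beta<1$, but it breaks down at $\beta=1$. We therefore study $W=\tau_1v$ in the variable $s=\log\tau_1$. Up to an error that decays exponentially in $s$, it solves
$$ \tfrac12\left(\partial_s^2-3\partial_s\right)W+\Delta W=f, $$
where $\Delta$ is the Laplacian of $\omega_Y$ and $f$ comes from the curvature of the normal bundle of $Y$.

We show that $W$ has bounded gradient. The derivatives in the cusp directions of $Y$ nearly solve the homogeneous equation, so the maximum principle bounds them in terms of the derivatives $e_aW$. If the gradient were unbounded, rescaling would then give a Lipschitz solution of the homogeneous equation on the product of a Euclidean space and an open stratum of $Y$, nonconstant along the stratum. This is impossible because the stratum has finite volume.

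\subsection*{Further questions}
Tian and Yau also construct K\"ahler--Einstein metrics when $K_X+D$ is nef, big and ample modulo $D$ \cite{TY87}. These need not be comparable to a product of cusps, and our argument does not apply to them. It would be interesting to know which of them are good.

We could also ask whether the Bergman metric of Teichm\"uller space descends to a good metric on $\Mgbar$.

\subsection*{Organization of the paper}
Section \ref{secPrelim} contains preliminaries and a criterion for goodness. In Section \ref{secConvergence}, we prove the estimate with $\beta<1$. The gradient estimate is proved in Section \ref{secGradient}. We prove Theorems \ref{mainAsymptotics} and \ref{mainGood} and Corollary \ref{mainChern} in Section \ref{secAsymptotics}, and Corollary \ref{mainModuli} in Section \ref{secModuli}.

\section{Preliminaries}
\label{secPrelim}
By a \emph{pair} $(X,D)$, we mean a connected projective manifold and a reduced normal crossing divisor with $K_X+D$ ample. We allow $D=0$, and we allow $X$ to be a point. The letter $C$ denotes a constant which may change from line to line.

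\subsection{Adapted charts}
\label{subsecCharts}
An \emph{adapted chart} is a closed polydisc, centered at the origin and of radius at most $e^{-2}$, inside a coordinate chart in which $D=\{z_1\cdots z_k=0\}$. Estimates in such a chart are made on the complement of $D$. We always use finitely many charts, and our partitions of unity are smooth across $D$.

For $a\leq k$, write $z_a=\exp(-\tau_a/2+i\theta_a)$. Then,
\begin{equation}
\label{eqnPolar}
P_a=-\tau_a\partial_{\tau_a}-\tfrac{i}{2}\tau_a\partial_{\theta_a},\qquad e_a\overline{e}_a=\partial_{\tau_a}^2+\tfrac14\partial_{\theta_a}^2.
\end{equation}
The \emph{model metric} is the Hermitian metric for which the $P_a$ are orthonormal. A \emph{weight} $w$ is a product of real powers of the $\tau_a$. We use the notation $\OO(w)$ from the introduction, and $\OO(w\tau_a^{-\infty})$ means $\OO(w\tau_a^{-N})$ for all $N$. The usual symbol $O$ makes no claim about derivatives.

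We have $P_a\tau_a=-\tau_a$ for $a\leq k$, and the brackets of the $P_a,\overline{P}_a$ are constant linear combinations of these fields. Thus $\OO(w)\OO(w')=\OO(ww')$, and $\partial$ and $\dbar$ preserve $\OO(w)$. A smooth function on $X$ is $\OO(1)$. If it vanishes on the branch $\{z_a=0\}$, it is $\OO(\tau_a^{-\infty})$.

Suppose that $z'$ is another adapted chart, in which $z'_a$ and $z_a$ define the same branch. Then $z_a'/z_a$ is a unit. Hence $\tau_a'-\tau_a$ is smooth, and $e_a'-e_a$ is a holomorphic section of $T_X(-\log D)$ vanishing on that branch. It follows that
\begin{equation}
\label{eqnChange}
P_a'=P_a+\OO(1/\tau_a),
\end{equation}
and that the classes $\OO(w)$ do not depend on the chart. The local functions $\sum_a\log\tau_a$ differ by $\OO(1)$ on overlaps. Gluing them by a partition of unity gives a proper function
$$ \rho\colon X\setminus D\to[0,\infty)\quad\text{with}\quad d\rho=\OO(1). $$

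Around a point $p\notin D$, we have the \emph{quasi-coordinates} $\zeta$ given by
$$ z_a=z_a(p)\exp(\tau_a(p)\zeta_a)\quad(a\leq k),\qquad z_a=z_a(p)+\zeta_a\quad(a>k), $$
where $\zeta$ ranges over a small polydisc independent of $p$. For $a\leq k$, we have $\tau_a=\tau_a(p)(1-2\operatorname{Re}\zeta_a)$ and $P_a=(1-2\operatorname{Re}\zeta_a)\partial/\partial\zeta_a$. So $F=\OO(w)$ says that each $C^j$ norm of $F$ in these coordinates is at most $C_jw(p)$. In particular, the interior Schauder estimates and the Harnack inequality hold with constants independent of $p$, for operators that have $\OO(1)$ coefficients and are uniformly elliptic in the model metric.

\begin{lem}
\label{lemBasic}
Let $F=\OO(w)$ and $a\leq k$.
\begin{enumerate}
\item If $|F|\leq Cw\tau_a^{-\beta}$ with $\beta>0$, then $F=\OO(w\tau_a^{-\beta'})$ for all $\beta'<\beta$.
\item The functions $\partial_{\theta_a}F$ and $F-F|_{\theta_a=0}$ are $\OO(w\tau_a^{-\infty})$.
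\end{enumerate}
\end{lem}
\begin{proof}
For (1), apply $\|F\|_{C^j}\leq C\|F\|_{C^0}^{1-j/N}\|F\|_{C^N}^{j/N}$ in quasi-coordinates, with $N$ large.

For (2), consider a circle on which only $\theta_a$ varies. If $j\geq1$, then $\partial_{\theta_a}^jF$ has mean zero on it. So, for any smooth $F$,
\begin{equation}
\label{eqnCircle}
\sup|(\tau_a\partial_{\theta_a})^jF|\leq\frac{2\pi}{\tau_a}\sup|(\tau_a\partial_{\theta_a})^{j+1}F|,
\end{equation}
where the suprema are over the circle. Iterating gives $|\partial_{\theta_a}F|\leq C_Nw\tau_a^{-N}$ for all $N$. Since $\partial_{\theta_a}$ commutes with all $P_b$ and $\overline{P}_b$, the same holds for the derivatives of $F$. Integrating in $\theta_a$ gives the last claim.
\end{proof}

\subsection{Boundary components and strata}
\label{subsecStrata}
Let $Y$ be a connected component of the normalization of $D$, and let $E\subset Y$ be the set of points whose image lies on a further branch of $D$. Then $E$ is a normal crossing divisor. By adjunction, $K_Y+E$ is the pullback of $K_X+D$ under a finite map, so $(Y,E)$ is again a pair. We call it a \emph{boundary component} of $(X,D)$.

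Repeating this construction $m\geq0$ times gives the \emph{strata} $(S,E_S)$ of codimension $m$. Such a stratum is immersed in $X$, and along it $m$ branches of $D$ are consistently labelled. We write $S^\circ=S\setminus E_S$. No other branch passes through the image of a point of $S^\circ$.

The normal exponential map of the immersion $Y\to X$ is a local diffeomorphism on a small disc bundle $U_Y$. We pull back the complex structure, the divisor $D$ and all functions and metrics to $U_Y$, without changing their names. Then $Y$ is an embedded smooth component of $D$ in $U_Y$. Let $\sigma$ be a section of a line bundle on $U_Y$ with divisor $Y$. Choose a smooth Hermitian metric on this bundle and put
$$ t_Y=-\log\|\sigma\|^2. $$
We may assume that $t_Y\geq1$ and that the closure of $\{t_Y\geq T\}$ in $U_Y$ is compact for large $T$. The form $\ddb t_Y$ extends smoothly to $U_Y$. In a chart where $Y=\{z_a=0\}$, the difference $t_Y-\tau_a$ is smooth.

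\subsection{The K\"ahler--Einstein metric}
A K\"ahler form on $X\setminus D$ is of \emph{Poincar\'e type} if it is $\OO(1)$ and bounded below by a positive multiple of the model metric in each adapted chart. Such a metric is complete and has finite volume.

\begin{thm}[\cite{CY80}, \cite{Kob84}, \cite{TY87}]
\label{thmKE}
For any pair $(X,D)$, there is a K\"ahler metric $\omega$ of Poincar\'e type with $\Ric\omega=-\omega$.
\end{thm}

This is usually stated for simple normal crossings, an assumption which only serves to write down a reference metric. In general, choose a positively curved metric on $K_X+D$, with curvature form $\omega_0$ and associated volume form $\Omega$ on $X\setminus D$. Choose cutoff functions $\chi_Y$, compactly supported in $U_Y$ and equal to $1$ near $Y$. Let $\varphi$ be the sum of the pushforwards to $X$ of the functions $-2\chi_Y\log(1+t_Y/R)$. For $R$ large, $\omega_1=\omega_0+\ddb\varphi$ is of Poincar\'e type, since the terms involving $\ddb t_Y$ or derivatives of $\chi_Y$ are $O(1/R)$ with respect to $\omega_0$. Also, $F=\log(e^\varphi\Omega/\omega_1^n)$ is $\OO(1)$. The theorem of Cheng and Yau, applied in quasi-coordinates as in \cite{Kob84}, gives $u=\OO(1)$ such that $\omega=\omega_1+\ddb u$ is comparable to $\omega_1$ and $\omega^n=e^{u+F}\omega_1^n$. This is the required metric.

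By Yau's Schwarz lemma \cite{Yau78}, it is the only complete K\"ahler metric with $\Ric\omega=-\omega$. Writing $h_{a\bar b}=-i\,\omega(e_a,\overline{e}_b)$, the Einstein equation reads
\begin{equation}
\label{eqnKE}
\omega=\ddb\log\det h.
\end{equation}
Theorem \ref{thmKE} applies to each stratum $S$. We denote the resulting metric on $S^\circ$ by $\omega_S$ and put $\Delta_S=\tr_{\omega_S}\ddb$.

\subsection{A criterion for goodness}

\begin{lem}
\label{lemCriterion}
Let $\omega$ be a K\"ahler form of Poincar\'e type. Suppose that, in adapted charts covering $D$,
$$ \omega(P_a,\overline{P}_b)=\OO(1/\tau_b)\quad\text{whenever } a\neq b. $$
Then the entries of $\partial h\cdot h^{-1}$ are $\OO(1)$, and $\omega$ is good on $T_X(-\log D)$ and on its dual.
\end{lem}
\begin{proof}
Let $J=\operatorname{diag}(\tau_1,\dots,\tau_n)$. The matrix of $\omega$ in the frame $(P_a)$ is $H=JhJ$. It is $\OO(1)$ and its determinant is bounded below, which gives the first condition for goodness.

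The matrix $B=hJ^2=J^{-1}HJ$ has entries $H_{a\bar b}\tau_b/\tau_a$, so $B=\OO(1)$ by assumption. Since $\det B=\det H$, we also have $B^{-1}=\OO(1)$. Thus,
$$ \partial h\cdot h^{-1}=\partial B\cdot B^{-1}-2B\,(\partial\log J)\,B^{-1}=\OO(1). $$
The exterior derivative of this matrix is then $\OO(1)$ as well. The same holds in any other holomorphic frame, since the transition matrix is smooth on $X$. The connection matrix of the dual metric is the negative of the transpose.
\end{proof}

\begin{rmk}
\label{rmkNotGood}
The rate $1/\tau_b$ cannot be relaxed by a logarithm. Take $n=2$, $k=1$, $\tau=\tau_1$ and $F(\tau)=(\log\tau)/\tau$. For large $\tau$, the form
$$ \ddb\left(-2\log\tau+|z_2|^2+F(\tau)\operatorname{Re}z_2\right) $$
is of Poincar\'e type, and it differs from a product by $\OO(\tau^{-\beta})$ for every $\beta<1$. Here $h_{2\bar1}=-F'/2$, $h_{2\bar2}=1$ and $\det h\sim2/\tau^2$. The $(2,1)$ entry of $\partial h\cdot h^{-1}$ is
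$$ \frac{F''}{2\det h}\,\frac{dz_1}{z_1}\sim\frac{\log\tau}{2}\cdot\frac{dz_1}{z_1\tau}, $$
which does not have Poincar\'e growth.
\end{rmk}

\section{Convergence to the boundary metric}
\label{secConvergence}
In this section, we compare $\omega$ with a product metric along a boundary component. The use of barrier functions for this purpose goes back to \cite{Sch98} and \cite{RZ12}. We give the details since we need exponents arbitrarily close to $1$, uniformly up to the crossings.

\subsection{Setup and notation}
Fix a boundary component $(Y,E)$. Write $t=t_Y$ and $\Theta=\ddb t$. We work on the subset $\{t\geq t_0\}$ of $U_Y\setminus D$, with $t_0$ large. Cover its closure by adapted charts in which $Y=\{z_1=0\}$, with a subordinate partition of unity $(\chi_j)$. In each chart, write $\tau=\tau_1$ and $z'=(z_2,\dots,z_n)$. Functions and forms on $Y$ are pulled back to the $j$-th chart by its projection $p_j\colon z\mapsto z'$.

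Let $h^Y$ be the matrix of $\omega_Y$ in the frame $e_2,\dots,e_n$. In the $j$-th chart, define
$$ v_j=\log\frac{t^2\det h}{2\det h^Y},\qquad \gamma_j=\omega_Y+\frac{2i\,\partial t\wedge\dbar t}{t^2}. $$
Since $\omega$ and $\omega_Y$ are of Poincar\'e type, $v_j=\OO(1)$. Since $t-\tau$ is smooth,
\begin{equation}
\label{eqnGamma}
\gamma_j=\alpha_1+\omega_Y+\OO(1/\tau).
\end{equation}

\begin{lem}
\label{lemEquation}
The function $v=\sum_j\chi_jv_j$ satisfies, in the $j$-th chart,
\begin{align}
\omega&=\gamma_j-\frac{2\Theta}{t}+\ddb v+\OO(\tau^{-\infty}),\label{eqnForm}\\
\log\frac{\omega^n}{\gamma_j^n}&=v+\OO(\tau^{-\infty}).\label{eqnVolume}
\end{align}
\end{lem}
\begin{proof}
We first check these with $v_j$ in place of $v$. Equation \eqref{eqnForm} follows from \eqref{eqnKE} for $\omega$ and $\omega_Y$. The determinant of $\gamma_j$ in the frame $(e_a)$ is $2t^{-2}|e_1t|^2\det h^Y$, and $e_1t=-1+\OO(\tau^{-\infty})$. This gives \eqref{eqnVolume}.

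It remains to show that $v_j-v_l=\OO(\tau^{-\infty})$ on overlaps. By Lemma \ref{lemBasic}, it is enough to show that $|v_j-v_l|\leq C|z_1|$. The two functions $\log\det h$ differ by $\log|d|^2$, where the unit $d$ is the determinant of the change of logarithmic frames. The two sections $e_1$ agree along $Y$, so the two functions $\log\det h^Y$ on $Y$ differ by the restriction of $\log|d|^2$. Thus, at a point $q$,
$$ v_j-v_l=\log\frac{|d(q)|^2}{|d(p_jq)|^2}+\Phi(p_lq)-\Phi(p_jq), $$
where $\Phi=\log\det h^Y$ in the $l$-th chart. The first term is $O(|z_1|)$. The coordinates $\log z_a$, for $2\leq a\leq k$, and $z_a$, for $a>k$, differ by $O(|z_1|)$ at the points $p_jq$ and $p_lq$. Since the $e_a\Phi$ are bounded, the result follows.
\end{proof}

\subsection{Decay of $v$}

\begin{lem}
\label{lemDecay}
We have $v=\OO(\tau^{-\beta})$ for all $\beta<1$.
\end{lem}
\begin{proof}
For a $(1,1)$-form $\eta$, set
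$$ \Lambda\eta=\sum_j\chi_j\int_0^1\tr_{(1-\lambda)\gamma_j+\lambda\omega}(\eta)\,d\lambda. $$
The operator $\Lambda\ddb$ is uniformly elliptic with $\OO(1)$ coefficients. For $\eta=\omega-\gamma_j$, the $j$-th integral equals $\log(\omega^n/\gamma_j^n)$. So Lemma \ref{lemEquation} gives
\begin{equation}
\label{eqnLinearized}
\Lambda\ddb v-v=\OO(1/\tau).
\end{equation}

Suppose that $0<\beta<1$ and that, for some $c>0$ and $t_1\geq t_0$,
\begin{equation}
\label{eqnBarrier}
\Lambda\ddb(t^{-\beta})\leq(1-c)t^{-\beta}\quad\text{on }\{t\geq t_1\}.
\end{equation}
We claim that $v=\OO(\tau^{-\beta})$. For $K$ large, the bounded function $F=\pm v-Kt^{-\beta}$ satisfies $\Lambda\ddb F\geq F$ on $\{t\geq t_1\}$ and $F\leq0$ on $\{t=t_1\}$. For $\delta>0$, the function $F-\delta\rho$ attains its maximum on $\{t\geq t_1\}$. If the maximum is positive, it is attained at an interior point, where
$$ F\leq\Lambda\ddb F\leq\delta\Lambda\ddb\rho\leq C\delta. $$
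So $F-\delta\rho\leq C\delta$ everywhere. Letting $\delta\to0$ gives $|v|\leq Kt^{-\beta}$, and the claim follows from the Schauder estimates for \eqref{eqnLinearized}.

To check \eqref{eqnBarrier}, note that
$$ t^\beta\Lambda\ddb(t^{-\beta})=\beta(\beta+1)\,\Lambda\left(\frac{i\,\partial t\wedge\dbar t}{t^2}\right)-\frac{\beta\,\Lambda\Theta}{t}. $$
The right hand side is at most $C\beta$, so \eqref{eqnBarrier} holds for some small $\beta_0>0$. By the claim and \eqref{eqnForm}, we get $\omega=\gamma_j+\OO(\tau^{-\beta_0})$. Using this, we see that the right hand side tends uniformly to $\beta(\beta+1)/2$ as $t\to\infty$. Thus \eqref{eqnBarrier} holds for all $0<\beta<1$.
\end{proof}

\begin{cor}
\label{corProduct}
In an adapted chart of any pair, let $I\subset\{1,\dots,k\}$ and let $S$ be the stratum given by $z_a=0$ for $a\in I$. Then,
$$ \omega=\sum_{a\in I}\alpha_a+\omega_S+\sum_{a\in I}\OO(\tau_a^{-1/2}). $$
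\end{cor}
\begin{proof}
For $I=\{1\}$, this follows from \eqref{eqnGamma}, \eqref{eqnForm} and Lemma \ref{lemDecay} where $\tau_1$ is large, and it is trivial where $\tau_1$ is bounded. The general case follows by induction, applying the result to $(Y,E)$.
\end{proof}

\section{A gradient estimate}
\label{secGradient}

\subsection{Setup and notation}
Let $(Y,E)$ be a pair. In this section, the adapted charts, the strata and the function $\rho$ are those of $(Y,E)$. Fix $s_0\geq0$ and consider, on $N=[s_0,\infty)\times Y^\circ$, the operator
$$ \LL=\tfrac12\left(\partial_s^2-3\partial_s\right)+\Delta_Y. $$
We give $N$ the product metric. On $N$, the notation $\OO$ includes derivatives by $\partial_s$, and we also allow powers of $e^s$ as weights.

\begin{thm}
\label{thmGradient}
Let $f$ be the trace with respect to $\omega_Y$ of a smooth real $(1,1)$-form on $Y$. Let $W$ be a real function on $N$ such that $W=\OO(e^{\epsilon s})$ for all $\epsilon>0$ and
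$$ \LL W=f+\OO(e^{-s/2}). $$
Then $dW=\OO(1)$.
\end{thm}

Fix a finite cover of $Y$ by adapted charts. For $0<\epsilon\leq\frac1{12}$, define the finite numbers
$$ A_\epsilon=1+\sup_Ne^{-\epsilon s}|dW|,\qquad b_\epsilon=\sup e^{-\epsilon s}|e_aW|, $$
where the second supremum is over all the charts, all indices $a$ and all $s\geq s_0$. (If $Y$ is a point, put $b_\epsilon=0$.) Note that $A_\epsilon$ can only increase as $\epsilon$ decreases. In the rest of this section, constants do not depend on $\epsilon$.

Let $Q$ be a monomial of positive degree in $\partial_s$ and the $P_a,\overline{P}_a$. Then,
\begin{equation}
\label{eqnHigher}
|QW|\leq C_QA_\epsilon e^{\epsilon s}.
\end{equation}
Indeed, for $s\leq s_0+1$ this follows from $W=\OO(e^s)$. At any other point $p$, we apply the interior estimates to $W-W(p)$, using that $\LL$ kills constants and that $\LL W=\OO(1)$.

\begin{proof}[Proof of Theorem \ref{thmGradient}]
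By Corollary \ref{corBounded} below, $A_\epsilon$ is bounded. Now let $\epsilon\to0$ in \eqref{eqnHigher}.
\end{proof}

\subsection{A Liouville theorem}
The use of the Harnack inequality in the next proof is the classical argument for Liouville theorems of Choquet--Deny type.

\begin{lem}
\label{lemLiouville}
Let $S$ be a stratum and let $L$ be a real second order operator on $\R^m$ with constant coefficients, positive definite leading part and no term of order zero. Let $F$ be a real function on $\R^m\times S^\circ$ with bounded gradient such that $(L+\Delta_S)F=0$. Then $F$ is constant along $S^\circ$.
\end{lem}
\begin{proof}
First, let $F_0$ be a real function on $S^\circ$ with bounded gradient such that $\Delta_SF_0$ is a constant $c$. We claim that $F_0$ is constant. Since $\omega_S$ is complete and of finite volume, there are compactly supported cutoff functions $\chi_R$ increasing to $1$ with $\int|d\chi_R|\to0$. Integrating the equation against $\chi_R$ gives $c=0$. Integrating it against $\chi_R\arctan F_0$ then gives
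$$ \int\chi_R\frac{|dF_0|^2}{1+F_0^2}\leq C\int|d\chi_R|\to0, $$
which proves the claim.

Next, let $B$ be a bounded real solution on $\R^m\times S^\circ$, and let $x_l$ be a coordinate on $\R^m$. By the interior estimates, $B$ has bounded gradient, and $\partial_{x_l}B$ is again a solution. Suppose that $\mu=\sup\partial_{x_l}B$ is positive. The function $\mu-\partial_{x_l}B$ is a nonnegative solution with infimum zero. By the Harnack inequality, it is less than $\mu/2$ on arbitrarily long segments parallel to the $x_l$-axis. This contradicts the boundedness of $B$. Applying the same argument to $-B$, we see that $B$ is a function on $S^\circ$. By the claim, it is constant.

Finally, each $\partial_{x_l}F$ is a bounded solution and hence constant. So $F$ is the sum of a linear function on $\R^m$ and a function $F_0$ on $S^\circ$. Then $\Delta_SF_0$ is constant, and the claim applies once more.
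\end{proof}

\subsection{Derivatives along the strata}
We now use a rescaling argument. Limits on products of cusps and strata are a familiar tool for metrics of Poincar\'e type; see for example \cite{Auv17}.

\begin{lem}
\label{lemTangential}
If $A_\epsilon\to\infty$ as $\epsilon\to0$, then $b_\epsilon/A_\epsilon\to0$.
\end{lem}
\begin{proof}
Suppose not. Then there are $c>0$, a chart, an index $b$, numbers $\epsilon_j\to0$ and points $(s_j,y_j)$ with $y_j$ in this chart such that
$$ W_j=\frac{W-W(s_j,y_j)}{A_{\epsilon_j}e^{\epsilon_js_j}}\qquad\text{satisfies}\qquad|e_bW_j(s_j,y_j)|\geq c. $$
Since $dW$ is bounded where $s$ is bounded, $s_j\to\infty$. By \eqref{eqnHigher},
\begin{equation}
\label{eqnRescaled}
|QW_j|\leq C_Qe^{\epsilon_j(s-s_j)}
\end{equation}
for all $Q$ of positive degree. Also, $\LL W_j\to0$ uniformly.

Passing to a subsequence, we may assume that $y_j\to y\in Y$. Let $I$ be the set of branches of $E$ through $y$ and let $S$ be the corresponding stratum, so that $y\in S^\circ$. If $I$ is empty, then $S=Y$. For $a\in I$, the numbers $T_{a,j}=\tau_a(y_j)$ tend to infinity. On the other hand, $e_b=P_b/\tau_b$, so \eqref{eqnRescaled} shows that $\tau_b(y_j)$ is bounded. Thus $b\notin I$, and $e_b$ defines a tangent vector to $S$ at $y$.

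We construct a limit of the $W_j$ on $\R\times\R^I\times S^\circ$. Near a point of $S^\circ$, choose adapted coordinates $((z_a)_{a\in I},q)$, with the branches labelled as they are along $S$. Given $x=(x_0,(x_a)_{a\in I})$, let $F_j(x,q)$ be the value of $W_j$ at the point with remaining coordinates $q$ and with
$$ s=s_j+x_0,\qquad\tau_a=T_{a,j}e^{x_a},\qquad\theta_a=0\qquad(a\in I). $$
On any compact set of $(x,q)$, this is defined for large $j$, and its derivatives of positive order are bounded by \eqref{eqnRescaled}.

Changing the chart changes each $\tau_a$ by $O(1)$, changes the angles $\theta_a$, and moves $q$ by $o(1)$. As the $\theta_a$-circle has length $O(1/\tau_a)$, the point of $N$ moves by a distance that tends to zero. So the functions $F_j$ defined by two charts differ by $o(1)$ on compact sets. For the same reason, in the original chart, $F_j(0,y)\to0$ and $e_bF_j(0,y)-e_bW_j(s_j,y_j)\to0$.

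Since $S^\circ$ is connected, a subsequence of the $F_j$ converges smoothly on compact sets to a function $F$ on $\R\times\R^I\times S^\circ$. It has bounded gradient because $\epsilon_j\to0$, and $|e_bF(0,y)|\geq c$.

We pass to the limit in the equation using Corollary \ref{corProduct} and \eqref{eqnPolar}. The terms $\tau_a^2\partial_{\theta_a}^2W_j$, for $a\in I$, tend to zero by \eqref{eqnCircle} and \eqref{eqnRescaled}. We get
$$ \Big(\tfrac12\left(\partial_{x_0}^2-3\partial_{x_0}\right)+\tfrac12\sum_{a\in I}\left(\partial_{x_a}^2-\partial_{x_a}\right)+\Delta_S\Big)F=0. $$
By Lemma \ref{lemLiouville}, $e_bF(0,y)=0$, which is a contradiction.
\end{proof}

\subsection{Derivatives in the cusp directions}
The limit $F$ above may be a nonzero linear function of $x$, so rescaling alone does not bound the derivatives in the cusp directions. For these, we use the maximum principle.

Let $Z$ be a boundary component of $(Y,E)$, and write $t=t_Z$ in this subsection. In a chart where $Z=\{z_a=0\}$, we have the real vector field $\tau_a\partial_{\tau_a}$. Glue these fields by a partition of unity to a field $\xi$ on $\{t\geq T_0\}\subset U_Z\setminus E$, where $T_0$ is large. By \eqref{eqnChange},
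\begin{equation}
\label{eqnXi}
\xi=\tau_a\partial_{\tau_a}+\OO(1/\tau_a)
\end{equation}
in each such chart. For $T\geq T_0$, let $N_T=[s_0,\infty)\times\{t\geq T\}$.

\begin{lem}
\label{lemMaximum}
Let $F$ be a smooth real function on $N$ or on $N_T$ such that $e^{-s}F$ is bounded above. If $\LL F\geq0$ and $F\leq0$ on the boundary, then $F\leq0$.
\end{lem}
\begin{proof}
We have $\LL e^{2s}=-e^{2s}$, and $\Delta_Y\rho$ is bounded. So $\Psi=Ke^{2s}+\rho$ satisfies $\LL\Psi<0$ for $K$ large. For $\delta>0$, the function $F-\delta\Psi$ tends to $-\infty$ outside compact sets and has no interior maximum. Thus $F\leq\delta\Psi$, and we let $\delta\to0$.
\end{proof}

\begin{lem}
\label{lemNormal}
The function $\partial_sW$ is bounded. Moreover, if $T_0$ is large enough and $T\geq T_0$, then
$$ |\xi W|\leq C\left(1+Tb_\epsilon+T^{-1/2}A_\epsilon\right)e^{\epsilon s}\quad\text{on }N_T, $$
where $C$ does not depend on $T$ or $\epsilon$.
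\end{lem}
\begin{proof}
As $f$ does not depend on $s$, we have $|\LL\partial_sW|\leq Ce^{-s/2}$. Also, $\LL e^{-s/2}=\frac78e^{-s/2}$. The first claim follows from Lemma \ref{lemMaximum} applied to $\pm\partial_sW+2Ce^{-s/2}-K$ with $K$ large.

For the second claim, work in a chart where $Z=\{z_a=0\}$. By Corollary \ref{corProduct},
$$ \Delta_Y=\tfrac12\tau_a^2\partial_{\tau_a}^2+\tfrac18\tau_a^2\partial_{\theta_a}^2+\Delta_Z+\mathcal{R}, $$
where $\mathcal{R}$ is a second order operator with $\OO(\tau_a^{-1/2})$ coefficients and no term of order zero. The field $\tau_a\partial_{\tau_a}$ commutes with the first and third terms. Its commutator with the second is a multiple of $\tau_a^2\partial_{\theta_a}^2$, whose value on $W$ is at most $CA_\epsilon e^{\epsilon s}/\tau_a$ in absolute value by \eqref{eqnCircle} and \eqref{eqnHigher}. Together with \eqref{eqnXi} and \eqref{eqnHigher}, this gives
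$$ \left|[\LL,\xi]W\right|\leq CA_\epsilon e^{\epsilon s}t^{-1/2}. $$
A smooth form on $Y$ differs from the pullback of its restriction to $Z$ by $\OO(\tau_a^{-\infty})$. So, by Corollary \ref{corProduct} again, $f$ differs from an $\OO(1)$ function independent of $z_a$ by $\OO(\tau_a^{-1/2})$. Thus $|\xi f|\leq Ct^{-1/2}$, and we get a constant $C_1$ with
\begin{equation}
\label{eqnXiW}
|\LL(\xi W)|\leq C_1\left(A_\epsilon e^{\epsilon s}t^{-1/2}+e^{-s/2}\right).
\end{equation}

The formula for $\Delta_Y$ also gives $\Delta_Yt^{-1/2}=(\frac38+O(t^{-1/2}))t^{-1/2}$, which is at least $\frac14t^{-1/2}$ if $T_0$ is large. Since $\epsilon\leq\frac1{12}$, it follows that
\begin{equation}
\label{eqnBarriers}
\LL\left(e^{\epsilon s}t^{-1/2}\right)\geq\tfrac18e^{\epsilon s}t^{-1/2},\qquad\LL e^{\epsilon s}\leq0.
\end{equation}

Let $\mu$ be the supremum of $e^{-\epsilon s}|\xi W|$ on the boundary of $N_T$. On $\{s=s_0\}$, the function $\xi W$ is bounded. On $\{t=T\}$, we use \eqref{eqnXi} and $\partial_{\tau_a}=-\operatorname{Re}e_a$. We find that
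$$ \mu\leq C\left(1+Tb_\epsilon+A_\epsilon/T\right). $$
Now consider
$$ F=\pm\xi W+8C_1A_\epsilon e^{\epsilon s}\left(t^{-1/2}-T^{-1/2}\right)+2C_1e^{-s/2}-(\mu+2C_1)e^{\epsilon s}. $$
It is nonpositive on the boundary of $N_T$, and $\LL F\geq0$ by \eqref{eqnXiW} and \eqref{eqnBarriers}. By Lemma \ref{lemMaximum}, $F\leq0$. Therefore $|\xi W|\leq(\mu+2C_1+8C_1T^{-1/2}A_\epsilon)e^{\epsilon s}$, as required.
\end{proof}

\begin{cor}
\label{corBounded}
The numbers $A_\epsilon$ are bounded as $\epsilon\to0$.
\end{cor}
\begin{proof}
Let $T$ be large. We estimate $P_aW$ at a point of one of our charts. If $\tau_a\leq2T$, then $|P_aW|\leq2Tb_\epsilon e^{\epsilon s}$. Otherwise, $z_a$ defines a boundary component $Z$, and the point lifts to the corresponding set $N_T$. Then \eqref{eqnPolar}, \eqref{eqnCircle}, \eqref{eqnHigher} and \eqref{eqnXi} give
$$ |P_aW|\leq|\xi W|+CA_\epsilon e^{\epsilon s}/T. $$
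Combining these with Lemma \ref{lemNormal}, we get
$$ A_\epsilon\leq C\left(1+Tb_\epsilon+T^{-1/2}A_\epsilon\right), $$
where $C$ does not depend on $T$ or $\epsilon$. Fix $T$ with $CT^{-1/2}\leq\frac12$. Then $A_\epsilon\leq2C(1+Tb_\epsilon)$. If $A_\epsilon\to\infty$, this contradicts Lemma \ref{lemTangential}.
\end{proof}

\section{Asymptotics of $\omega$}
\label{secAsymptotics}
We return to the notation of Section \ref{secConvergence}.

\subsection{The equation for $\tau v$}

\begin{lem}
\label{lemW}
For $s_0$ large, there is a real function $W$ on $[s_0,\infty)\times Y^\circ$ with $dW=\OO(1)$ and $|W|\leq Cs$ such that, in each chart,
$$ v=\frac{W(\log\tau,z')}{\tau}+\OO(\tau^{-3/2}). $$
\end{lem}
\begin{proof}
By \eqref{eqnForm} and Lemma \ref{lemDecay}, we have $\omega-\gamma_j=\OO(\tau^{-3/4})$. Expanding the logarithm in \eqref{eqnVolume} and using \eqref{eqnGamma}, we get
$$ v=\tr_{\alpha_1+\omega_Y}\left(\ddb v-\frac{2\Theta}{t}\right)+\OO(\tau^{-3/2}). $$
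Put $f=2\tr_{\omega_Y}(\Theta|_Y)$. We have $\Theta=\Theta|_Y+\OO(\tau^{-\infty})$, and the derivatives of $v$ in $\theta_1$ are $\OO(\tau^{-\infty})$ by Lemma \ref{lemBasic}. Thus,
\begin{equation}
\label{eqnModel}
\tfrac12\tau^2\partial_\tau^2v+\Delta_Yv-v=\frac{f}{\tau}+\OO(\tau^{-3/2}).
\end{equation}

Let $V_j(s,z')$ be the value of $\tau v$ at the point of the $j$-th chart over $z'$ with $\tau=e^s$ and $\theta_1=0$. Then $V_j=\OO(e^{\epsilon s})$ for all $\epsilon>0$ by Lemma \ref{lemDecay}, and $\tau v=V_j(\log\tau,z')+\OO(\tau^{-\infty})$. For any function $V$ of $s=\log\tau$,
$$ \tau\left(\tfrac12\tau^2\partial_\tau^2-1\right)\frac{V}{\tau}=\tfrac12\left(\partial_s^2-3\partial_s\right)V. $$
So \eqref{eqnModel} becomes $\LL V_j=f+\OO(e^{-s/2})$.

The two points at which $v$ is evaluated to define $V_j(s,y)$ and $V_l(s,y)$ are at distance $O(e^{-s})$. Indeed, in either chart, their coordinates $\tau$ and $\theta_1$ differ by $O(1)$, and their projections to $Y^\circ$ are at distance $O(|z_1|)$. Since $dv=\OO(\tau^{-3/4})$, we get $|V_j-V_l|\leq Ce^{-3s/4}$. Interpolating as in Lemma \ref{lemBasic} gives $V_j-V_l=\OO(e^{-s/2})$.

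Let $W=\sum_j(\chi_j|_Y)V_j$. Then $W=V_j+\OO(e^{-s/2})$ over the $j$-th chart. This gives the formula for $v$, and shows that $W$ satisfies the hypotheses of Theorem \ref{thmGradient}. So $dW=\OO(1)$. As $W$ is bounded on $\{s=s_0\}$, we also get $|W|\leq Cs$.
\end{proof}

\subsection{Goodness}

\begin{proof}[Proof of Theorem \ref{mainAsymptotics}]
We may assume that the given chart is one of those used above, and shrink it so that $\tau\geq e^{s_0}$. Put $G=W(\log\tau,z')$. By Lemma \ref{lemW}, $dG=\OO(1)$ and $|G|\leq C\log\tau$. Equations \eqref{eqnGamma} and \eqref{eqnForm} give
$$ \omega=\alpha_1+\omega_Y+\ddb\left(\frac{G}{\tau}\right)+\OO\left(\frac1\tau\right). $$
When we expand $\ddb(G/\tau)$, every term containing a derivative of $G$ is $\OO(1/\tau)$. The remaining term is
$$ G\,\ddb\left(\frac1\tau\right)=G\,\frac{2i\,\partial\tau\wedge\dbar\tau}{\tau^3}=\frac{G}{\tau}\,\alpha_1, $$
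and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainGood}]
We check the hypothesis of Lemma \ref{lemCriterion}. Let $a\neq b$. If $b>k$, then $\tau_b=1$ and there is nothing to prove. If $b\leq k$, apply Theorem \ref{mainAsymptotics} to the branch $Y=\{z_b=0\}$. Both $\alpha_b$ and $\omega_Y$ vanish on the pair of vectors $(P_a,\overline{P}_b)$. Thus $\omega(P_a,\overline{P}_b)=\OO(1/\tau_b)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainChern}]
Choose adapted charts $w$ on $X'$ and $z$ on $X$ such that $\phi$ maps the first into the second. For $a\leq k$, the function $\phi^*z_a$ is a unit times a monomial $\prod_bw_b^{m_{ab}}$ in the equations of $D'$. So $\phi^*\tau_a$ is bounded below by a positive constant and equals $-\sum_bm_{ab}\log|w_b|^2+O(1)$. It follows that $\phi^*(dz_a/(z_a\tau_a))$ has Poincar\'e growth. Thus pullback by $\phi$ preserves both conditions for goodness. The result now follows from Theorem \ref{mainGood} and \cite[Theorem 1.4]{Mum77}, which states that the Chern forms of a good metric define closed currents representing the Chern classes of the bundle.
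\end{proof}

\section{Goodness on $\Mgbar$}
\label{secModuli}
In this section, we prove Corollary \ref{mainModuli}. Let $n=3g-3+r>0$.

\subsection{The local picture}
The stack $\Mgbar$ is smooth and its boundary $\delta$ has normal crossings. A chart at a stable curve with $k$ nodes is given by the base $B$ of a Kuranishi family, in which $\delta=\{z_1\cdots z_k=0\}$ \cite[Chapter XI]{ACG11}. Goodness on $\Mgbar$ means goodness in these charts.

Let $B'\to B$ be a finite surjective map of smooth germs which is unramified outside $\delta$. It is the toric map determined by a sublattice of finite index in $\pi_1(B\setminus\delta)=\mathbb{Z}^k$. Since $B'$ is smooth, this sublattice has a basis of vectors on the coordinate axes. So, in suitable coordinates $w$ on $B'$, the map is
\begin{equation}
\label{eqnKummer}
z_a=w_a^{m_a}\quad(a\leq k),\qquad z_a=w_a\quad(a>k).
\end{equation}
Under such a map, the $e_a$ and the $\tau_a$ only change by constant factors. Thus the logarithmic tangent bundle of $B$ pulls back to that of $B'$, and a metric on it is good if and only if its pullback is good.

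\subsection{The global picture}
We need two facts. First, there is a finite surjective morphism $\pi\colon X\to\Mgbar$ from a connected projective manifold which is \'etale over $\Mg$. This is due to Looijenga for $r=0$ and to Boggi and Pikaart in general \cite{Loo94} \cite{BP00} (see also \cite{Bog14}). For $g=0$, we can take the identity map.

Second, let $\lambda$ be the Hodge class and $\psi$ the sum of the cotangent classes at the marked points. On the stack,
$$ K_{\Mgbar}+\delta=13\lambda-\delta+\psi=\kappa_1+\lambda, $$
where $\kappa_1=12\lambda-\delta+\psi$ is ample and $\lambda$ is nef \cite{Cor93} \cite[Chapters XIII and XIV]{ACG11}. So $K_{\Mgbar}+\delta$ is ample.

\begin{proof}[Proof of Corollary \ref{mainModuli}]
Let $D$ be the reduced preimage of $\delta$ in $X$. Locally, $\pi$ has the form \eqref{eqnKummer}. So $D$ has normal crossings and $K_X+D=\pi^*(K_{\Mgbar}+\delta)$ is ample. The complete K\"ahler--Einstein metric of $\Mg$ pulls back to a complete K\"ahler--Einstein metric on $X\setminus D$. By uniqueness, this is the metric of Theorem \ref{thmKE}, and it is good by Theorem \ref{mainGood}. As $\pi$ is surjective, the previous subsection shows that the original metric and its dual are good near every point of $\Mgbar$.
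\end{proof}

\end{document}
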